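\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ep}{\varepsilon}
\newcommand{\te}{\theta}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\ze}{\zeta}
\newcommand{\pd}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\numberwithin{equation}{section}

\begin{document}

\title{Anomalous dissipation in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\alpha<\frac14$, we construct smooth solutions of the 2D Navier--Stokes equations whose dissipation rate stays bounded away from zero as the viscosity vanishes, although their initial velocities converge strongly in $L^2$ to a $C^\alpha$ shear flow and their forces tend to zero in $L^\infty_tL^r_x$ for all finite $r$. The dissipated fraction of the energy can be made arbitrarily close to one. To our knowledge, this is the first example of anomalous dissipation in two dimensions with compact data and forces. We also show that the forces alone cannot produce the anomaly, and that the exponent $\frac14$ is optimal for the mechanism that we use.
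\end{abstract}

\maketitle

\section{Introduction}

A viscous incompressible fluid on the torus $\TT^2$, where $\TT:=\RR/\ZZ$, moves according to the Navier--Stokes equations
\begin{equation}\label{E.NS}
\left\{
\begin{aligned}
\ &\pd_t u^\nu+u^\nu\cdot\nabla u^\nu+\nabla p^\nu=\nu\Delta u^\nu+f^\nu \quad&&\text{in }[0,1]\times\TT^2\,,\\
&\Div u^\nu=0&&\text{in }[0,1]\times\TT^2\,,
\end{aligned}
\right.
\end{equation}
with viscosity $\nu>0$ and body force $f^\nu$. For smooth solutions, the kinetic energy obeys
\begin{equation}\label{E.balance}
\frac{d}{dt}\,\frac12\|u^\nu\|^2=-\nu\|\nabla u^\nu\|^2+\int_{\TT^2}f^\nu\cdot u^\nu\,.
\end{equation}
Throughout the paper, $\|\cdot\|$ is the $L^2$ norm in space, points of $\TT^2$ are written $(x,y)$, and $\nabla^\perp:=(-\pd_y,\pd_x)$.

Our subject is {\em anomalous dissipation}, that is, the property
\begin{equation}\label{E.AD}
\liminf_{\nu\to0}\ \nu\int_0^1\|\nabla u^\nu(t)\|^2\,dt>0\,.
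\end{equation}
This is easy to achieve by placing energy at the viscous length $\sqrt\nu$ by hand, as in the flow $e^{-4\pi^2\nu k^2t}(\sin 2\pi ky,0)$ with $k\approx\nu^{-1/2}$. Such examples are excluded by requiring that
\begin{equation}\label{E.compact}
u^\nu(0)\text{ converges strongly in }L^2(\TT^2)\,,\qquad f^\nu\text{ converges strongly in }L^2([0,1]\times\TT^2)\,.
\end{equation}
Under~\eqref{E.compact}, only the nonlinearity can bring energy to the viscous scale. In three dimensions, Bru\`e and De Lellis~\cite{BD} proved that this happens for certain forced flows whose third component is a passive scalar; see~\cite{BCCDS,CP,JS,Li} for later developments.

In two dimensions the nonlinearity cannot create enstrophy, and the theory of Kraichnan~\cite{Kraichnan} and Batchelor~\cite{Batchelor} predicts that~\eqref{E.AD} fails. The rigorous results point in the same direction. Cheskidov, Lopes Filho, Nussenzveig Lopes and Shvydkoy~\cite{CLNS} ruled out~\eqref{E.AD} for initial vorticities bounded in $L^r$ with $r>1$. Lanthaler, Mishra and Par\'es-Pulido~\cite{LMP} did so when the solutions themselves converge strongly, and this was extended to forced flows in~\cite{JLLN}. Vortex sheets of distinguished sign were treated by De Rosa and Park~\cite{DP} and, allowing for forces, by Elgindi, Lopes Filho and Nussenzveig Lopes~\cite{ELN}. Local results can be found in~\cite{BLN,DP2}. Convex integration does give planar Euler flows that lose energy, even from H\"older continuous shear flows~\cite{CZZ}, but it does not produce solutions of~\eqref{E.NS} satisfying~\eqref{E.AD}.

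Each of the results excluding~\eqref{E.AD} assumes more than~\eqref{E.compact}. As far as we are aware, it was not known whether~\eqref{E.compact} alone prevents anomalous dissipation in two dimensions. Our main result shows that it does not, even if the forces converge to zero.

\begin{theorem}\label{T.main}
Let $0<\alpha<\frac14$ and $\eta>0$. There are a nonzero shear flow $u_0=(U_0(y),0)$ of class $C^\alpha(\TT^2)$, constants $C>c>0$ and, for every small enough $\nu>0$, a smooth solution $(u^\nu,p^\nu,f^\nu)$ of~\eqref{E.NS}, such that:
\begin{enumerate}
\item $u^\nu(0)\to u_0$ in $L^2(\TT^2)$ as $\nu\to0$.
\item $\|f^\nu(t)\|_{L^r(\TT^2)}\leq\nu^{\frac1{12r}}\log\frac1\nu$ for all $t\in[0,1]$ and all $1\leq r<\infty$.
\item $c\leq\nu\|\nabla u^\nu(t)\|^2\leq C$ for all $t\in[0,1]$.
\item $\displaystyle\liminf_{\nu\to0}\,\nu\int_0^1\|\nabla u^\nu(t)\|^2\,dt\geq\frac{1-\eta}2\,\|u_0\|^2$.
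\end{enumerate}
\end{theorem}

No subsequence of viscosities is taken and, by~(3), the dissipation is not due to an initial layer. On the other hand, the data depend on $\nu$, and the forces are small but not identically zero. The theorem does not decide whether one can take $f^\nu\equiv0$.

One step of the proof resembles the gluing idea of Enciso, Fern\'andez and Ruiz~\cite{EFR}. They pass to a rotating frame, flatten the stream function in a region by means of a cutoff, and insert there a compactly supported stationary flow, which is then carried along rigidly. We insert thin stationary jets along material curves $x=X(t,y)+\text{const}$ of a shear flow. Our cutoff makes the ambient motion near each curve a uniform stretching instead of a rigid motion, so the jets can exchange energy with the flow that carries them. A jet of given enstrophy along a curve of length $L$ has energy proportional to $L^{-2}$, and it therefore absorbs energy when the curve gets shorter. The gluing succeeds provided that $X$ solves the nonlocal elliptic system
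\begin{equation}\label{E.reduced}
\left\{
\begin{aligned}
\ &X_{tt}+T(t)\,\pd_y\bigg(\frac{X_y}{\sqrt{1+X_y^2}}\bigg)=0\,,\\
&T=\frac{Z(\ka)}{L^3}\,,\qquad \ka'=L^2\,,\qquad L=\int_\TT\sqrt{1+X_y^2}\,dy\,,
\end{aligned}
\right.
\end{equation}
where $Z(\ka):=(1+\ka)^{-3/2}$. The function $\ka(t)\geq0$ measures the viscous decay of the jets, and the shear flow is $(X_t,0)$. We will find solutions for which $L(t)$ behaves like $t^{-a}$ with $0<a<\frac12$. The jets start with negligible energy because $L$ is unbounded, and they survive because $L^2$ is integrable. This is carried out in Section~\ref{S.flex}.

The amplification of vorticity layers that are being unsheared is the classical mechanism of Orr~\cite{Orr}. The closest earlier work in spirit is that of Shnirelman~\cite{Shnirelman}, who showed that forces which are small in $L^1_tL^2_x$ can drive an ideal fluid from one parallel flow to another. Expansions for large-amplitude oscillations of the type we use were studied by Cheverry~\cite{Cheverry}, and the time change $\ka$ is a version of Lundgren's transformation~\cite{Lundgren}.

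Two further results show which features of the construction are needed. The first is the standard enstrophy estimate. We record it because it shows that the dissipated enstrophy is already present in the data, in a component whose energy tends to zero.

\begin{proposition}\label{P.enstrophy}
Every smooth solution of~\eqref{E.NS} satisfies
\[
\nu\|\nabla u^\nu(t)\|^2\leq\nu\|\nabla u^\nu(0)\|^2+\frac12\int_0^t\|f^\nu(s)\|^2\,ds\,.
\]
In particular, if one keeps the forces of Theorem~\ref{T.main} and takes as initial datum a mollification of $u_0$ at scale $\sqrt\nu$, then the dissipation tends to zero.
\end{proposition}

The second concerns the regularity of $u_0$. The dissipation rate associated with a solution of~\eqref{E.reduced} will turn out to be $\frac34(1+\ka)^{-5/2}$, so the following theorem says that this system produces no anomaly when $\alpha=\frac14$.

\begin{theorem}\label{T.rigid}
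Let $(X_i,\ka_i)$ be a sequence of smooth solutions of~\eqref{E.reduced} on $[0,1]\times\TT$. Suppose that $L_i(0)\to\infty$ and that $\pd_tX_i(0)$ converges in $L^2(\TT)$ to a function $U_0\in C^{1/4}(\TT)$. Then $\ka_i(t)\to\infty$ for every $t\in(0,1]$.
\end{theorem}

\section{Flexibility results}\label{S.flex}

In this section we prove Theorem~\ref{T.main}. We first glue jets to an arbitrary smooth solution of~\eqref{E.reduced}, and then construct the solutions of~\eqref{E.reduced} that we need.

Given a smooth solution of~\eqref{E.reduced}, we write
\[
U:=X_t\,,\qquad \si:=X_y\,,\qquad m:=\sqrt{1+\si^2}\,,\qquad q=q(\si):=\frac\si m\,.
\]
Thus $\si_t=U_y$ and $U_t=-T\pd_yq$. Note also that $|q|\leq1$, $q'(\si)=m^{-3}$, $L\geq1$ and $T\leq L^{-3}$.

\begin{lemma}\label{L.identities}
Smooth solutions of~\eqref{E.reduced} satisfy
\begin{gather}
L'=\int_\TT q\,U_y\,dy\,,\qquad L''\geq T\|\pd_yq\|^2=\frac{\|U_t\|^2}T\,,\label{E.convex}\\
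\frac d{dt}\bigg(\|U\|^2+\frac{Z(\ka)}{L^2}\bigg)=Z'(\ka)=-\frac32(1+\ka)^{-5/2}\,.\label{E.energy}
\end{gather}
\end{lemma}

\begin{proof}
The formula for $L'$ holds because $m_t=q\si_t$. Since $\si_{tt}=-T\pd_y^2q$, one more derivative gives
\[
L''=\int_\TT m^{-3}\si_t^2\,dy+T\|\pd_yq\|^2\,.
\]
Finally, the derivative of $\|U\|^2$ is $2TL'$, and that of $Z(\ka)L^{-2}$ is $Z'(\ka)-2TL'$.
\end{proof}

The gluing is the content of the next result. We denote by $e_1,e_2$ the canonical basis of $\RR^2$.

\begin{proposition}\label{P.gluing}
Let $(X,\ka)$ be a smooth solution of~\eqref{E.reduced} on $I\times\TT$, where $I$ is a compact interval. There is a constant $C$ such that, for every small enough $\nu$, the Navier--Stokes equations with viscosity $\nu$ have a smooth solution $(u,p,f)$ on $I\times\TT^2$ with
\begin{gather}
\|f(t)\|_{L^r}\leq C\nu^{\frac1{12r}}\,,\label{E.force}\\
\bigg|\,\|u-Ue_1\|^2-\frac{Z(\ka)}{L^2}\bigg|+\bigg|\,\nu\|\nabla u\|^2-\frac34(1+\ka)^{-5/2}\bigg|\leq C\nu^{\frac1{12}}\label{E.norms}
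\end{gather}
for all $t\in I$ and $1\leq r<\infty$.
\end{proposition}

\begin{proof}
The constants in this proof depend on $(X,\ka)$, but not on $\nu$. Let
\[
\ep:=\sqrt\nu\,,\qquad P:=\frac1{\ep\lfloor\ep^{-2/3}\rfloor}\,.
\]
Then $1/(\ep P)$ is an integer, $\nu^{-1/6}\leq P\leq2\nu^{-1/6}$, and $\ep P^2=O(P^{-1})$.

\smallskip
{\em Step 1: The velocity field.} Consider the solution
\[
g(\ka,z):=c_*(1+\ka)^{-1/2}\exp\Big(-\frac{z^2}{4(1+\ka)}\Big)
\]
of the heat equation $g_\ka=g_{zz}$, with $c_*$ chosen so that $\int_\RR g_z^2\,dz=Z(\ka)$. Differentiating this identity gives $\int_\RR g_{zz}^2\,dz=-\frac12Z'(\ka)$. The stream function and the velocity profile of a jet are
\[
F(t,\ze):=L^{-2}g(\ka,L\ze)\,,\qquad v:=F_\ze=L^{-1}g_z(\ka,L\ze)\,.
\]
Using $\ka'=L^2$, we find
\begin{equation}\label{E.jet}
v_t+\frac{L'}L(v-\ze v_\ze)=v_{\ze\ze}\,,\qquad\int_\RR v^2\,d\ze=T\,,\qquad\int_\RR v_\ze^2\,d\ze=-\frac{Z'(\ka)}{2L}\,.
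\end{equation}

The shear flow stretches the curve $x=X(t,y)$ at the rate $m_t/m$, which depends on $y$. To make this rate uniform we let the nearby fluid slide along the curve with speed $b(t,y)$, where
\begin{equation}\label{E.b}
b_y+m_t=\frac{L'}L\,m\,,\qquad b(t,0)=0\,.
\end{equation}
The function $b$ is periodic in $y$ because $\int_\TT m\,dy=L$. Take a smooth cutoff $\chi$ which equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$, and define
\[
\Phi(t,y,\ze):=\chi\Big(\frac\ze{\sqrt P}\Big)\Big(\sqrt P\,F(t,\ze)+b(t,y)\,\ze\Big)\,.
\]
For small $\nu$, the function $\te\mapsto\Phi(t,y,\te/m)$ is supported in $|\te|\leq2m\sqrt P<P/2$. Let $\Psi(t,y,\te)$ be its $P$-periodic extension, and set
\[
W:=\Psi_\te\,,\qquad V:=\Phi_\ze\,.
\]
Then $V=mW$ when $\ze=\te/m$ and $|\te|\leq P/2$. Derivatives in $t$ and $y$ are taken at fixed $\te$ for $\Psi$ and $W$, and at fixed $\ze$ for $\Phi$ and $V$. The bound $\Phi=O(\sqrt P)$ persists under any fixed number of the operators $\pd_t$, $\pd_y$, $\pd_\ze$ and $\ze\pd_\ze$. Hence each derivative of $\Psi$ is $O(\sqrt P)$.

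We evaluate functions of $(t,y,\te)$ at
\[
\te=\frac{x-X(t,y)}\ep\,.
\]
Since $1/(\ep P)$ is an integer, a function which is $P$-periodic in $\te$ becomes a function on $I\times\TT^2$, and its integral in $x$ equals its average in $\te$, which we denote by $\av{\cdot}$. Our velocity field is
\begin{equation}\label{E.u}
u:=Ue_1+\nabla^\perp(\ep\Psi)=\big(U+\si W-\ep\Psi_y\,,\ W\big)\,.
\end{equation}
It is smooth and divergence-free.

\smallskip
{\em Step 2: The acceleration.} Let $D:=\pd_t+u\cdot\nabla$. By~\eqref{E.u} we have $Dy=W$ and $\ep D\te=u_1-U-\si u_2=-\ep\Psi_y$. Thus, for any function $h(t,y,\te)$,
\[
Dh=h_t+Wh_y-\Psi_yh_\te\,,\qquad\nu\Delta h=h_{\te\te}+(\ep\pd_y-\si\pd_\te)^2h\,.
\]
Applying this to~\eqref{E.u}, and recalling that $U_y=\si_t$, we obtain
\begin{equation}\label{E.N}
Du-\nu\Delta u=(N_1,N_2)+O(\ep P)\,,
\end{equation}
where
\[
N_2:=DW-m^2W_{\te\te}\,,\qquad N_1:=\si N_2+U_t+2\si_tW+\si_yW^2\,.
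\]

We first compute the component of $(N_1,N_2)$ along the curves. Since $\si\si_t=mm_t$ and $\si\si_y=mm_y$, and since $DV=mDW+W(m_t+Wm_y)$, we have
\begin{equation}\label{E.tangential}
\si N_1+N_2=\si U_t+mE\,,\qquad E:=DV+\frac{m_t}mV-V_{\ze\ze}\,,
\end{equation}
with $E$ extended periodically in $\te$. The chain rule gives $\Psi_y=\Phi_y-\ze m_yW$, so
\[
D\ze=-\frac{\Psi_y}m-\frac\ze m(m_t+Wm_y)=-\frac{\Phi_y+\ze m_t}m\,.
\]
Therefore
\begin{equation}\label{E.E}
E=V_t+\frac{VV_y-\Phi_yV_\ze}m+\frac{m_t}m(V-\ze V_\ze)-V_{\ze\ze}\,.
\end{equation}

In the region $|\ze|\leq\sqrt P$ one has $V=\sqrt P\,v+b$, $V_y=b_y$ and $\Phi_y=b_y\ze$. By~\eqref{E.jet} and~\eqref{E.b},
\[
E=\sqrt P\,\Big[v_t+\frac{b_y+m_t}m(v-\ze v_\ze)-v_{\ze\ze}\Big]+b_t+\frac{b_y+m_t}m\,b=b_t+\frac{L'}L\,b\,.
\]
In the region $\sqrt P\leq|\ze|\leq2\sqrt P$, the function $F$ and its derivatives are exponentially small in $P$. Hence $V$, $V_t$ and $V_y$ are $O(1)$, $V_\ze$ and $V_{\ze\ze}$ are $O(P^{-1/2})$, and $\Phi_y=O(P^{1/2})$, so every term in~\eqref{E.E} is $O(1)$. Finally, $E=0$ for $|\ze|\geq2\sqrt P$. Thus $E$ is bounded, and at each time it is supported in a subset of $\TT^2$ of measure $O(P^{-1/2})$. Consequently,
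\begin{equation}\label{E.Esmall}
\|E(t)\|_{L^r(\TT^2)}\leq CP^{-\frac1{2r}}\,.
\end{equation}

\smallskip
{\em Step 3: Averages.} Up to an exponentially small term which does not depend on $y$, the difference $V-\sqrt P\,v$ equals $b\,\pd_\ze\big(\ze\chi(\ze/\sqrt P)\big)$. This function is bounded, supported in $|\ze|\leq2\sqrt P$ and independent of $\ze$ for $|\ze|\leq\sqrt P$, and its $\ze$-derivative is $O(P^{-1/2})$. Hence~\eqref{E.jet} gives
\[
\int_\RR V^2\,d\ze=PT+O(\sqrt P)\,,\qquad\pd_y\int_\RR V^2\,d\ze=O(\sqrt P)\,,\qquad\int_\RR V_\ze^2\,d\ze=-\frac{PZ'(\ka)}{2L}+O(1)\,.
\]
As $d\te=m\,d\ze$, it follows that
\begin{equation}\label{E.averages}
\av{W^2}=\frac Tm+O(P^{-1/2})\,,\qquad\av{m^4W_\te^2}=-\frac{mZ'(\ka)}{2L}+O(P^{-1})\,,
\end{equation}
and the first formula can be differentiated once in $y$.

We have $\av W=0$, and an integration by parts in $\te$ yields
\[
\av{N_2}=\av{WW_y-\Psi_yW_\te}=\pd_y\av{W^2}\,.
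\]
By~\eqref{E.averages} and the equation for $X$,
\begin{equation}\label{E.mean}
\av{N_1}=U_t+\pd_y\big(\si\av{W^2}\big)=U_t+T\pd_yq+O(P^{-1/2})=O(P^{-1/2})\,.
\end{equation}

\smallskip
{\em Step 4: The pressure and the force.} The function
\[
H(t,y,\te):=\int_0^\te\big(N_1-\av{N_1}\big)\,d\te'
\]
is $P$-periodic in $\te$. Since $\pd_yN_1=O(P)$, we have $H_y=O(P^2)$, so
\[
\nabla(\ep H)=\big(N_1-\av{N_1}\big)(1,-\si)+O(\ep P^2)\,.
\]
Moreover, $\si U_t=-T\si\si_ym^{-3}=\pd_y(T/m)$, so~\eqref{E.tangential} can be rewritten as
\[
(N_1,N_2)=N_1\,(1,-\si)+\nabla\Big(\frac Tm\Big)+mE\,e_2\,.
\]
We take $p:=-T/m-\ep H$ and define $f:=Du-\nu\Delta u+\nabla p$. By~\eqref{E.N},
\[
f=\av{N_1}(1,-\si)+mE\,e_2+O(\ep P^2)\,,
\]
and~\eqref{E.force} follows from~\eqref{E.Esmall} and~\eqref{E.mean}.

To conclude, note that~\eqref{E.u} gives
\[
u-Ue_1=W(\si,1)+O(\ep\sqrt P)\,,\qquad\sqrt\nu\,\nabla u=W_\te\,(\si,1)\otimes(1,-\si)+O(\ep\sqrt P)\,.
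\]
The squared moduli of the leading terms are $m^2W^2$ and $m^4W_\te^2$. Integrating them over $\TT^2$ with the help of~\eqref{E.averages}, and using $\int_\TT m\,dy=L$, we obtain~\eqref{E.norms}.
\end{proof}

We now turn to the system~\eqref{E.reduced}. Since it is elliptic, we impose one condition at each end of the time interval.

\begin{lemma}\label{L.existence}
Let $S>0$ and $X_0\in C^\infty(\TT)$. There is a smooth solution of~\eqref{E.reduced} on $[0,S]\times\TT$ with
\[
X(0)=X_0\,,\qquad X_t(S)=0\,,\qquad\ka(0)=0\,,
\]
and such that, for all $t\in[0,S]$ and $h\in\RR$,
\begin{equation}\label{E.modulus}
\|X(t,\cdot+h)-X(t,\cdot)\|_{L^\infty}\leq\|X_0(\cdot+h)-X_0\|_{L^\infty}\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda:=\|X_0'\|_{L^\infty}$, and let $[s]$ denote the point of $[-\Lambda,\Lambda]$ closest to $s\in\RR$. Given $Y\in C^1([0,S]\times\TT)$, define $L_Y$, $\ka_Y$ and $T_Y$ by the second line of~\eqref{E.reduced}, with $[Y_y]$ in place of $X_y$ and with $\ka_Y(0)=0$. The continuous function $A:=T_Y\,q'([Y_y])$ satisfies $A_0\leq A\leq1$, where $A_0>0$ depends only on $\Lambda$ and $S$. We solve the linear problem
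\begin{equation}\label{E.linear}
w_{tt}+Aw_{yy}=-AX_0''\,,\qquad w(0)=0\,,\qquad w_t(S)=0\,,
\end{equation}
by a classical argument for planar elliptic equations.

Extend $A$ evenly across $t=0$ and $t=S$. Extend $w$ and the right-hand side oddly across $t=0$ and evenly across $t=S$. On the torus $(\RR/4S\ZZ)\times\TT$, the equation becomes
\[
(w_{tt}+w_{yy})+\frac{1-A}{1+A}\,(w_{tt}-w_{yy})=G\,,\qquad|G|\leq\|X_0''\|_{L^\infty}\,.
\]
The operator $(\pd_t^2-\pd_y^2)(\pd_t^2+\pd_y^2)^{-1}$ preserves these symmetries, has norm at most $1$ on $L^2$, and is bounded on $L^4$. By interpolation, its norm on $L^r$ is less than $(1+A_0)/(1-A_0)$ for some $r>2$. A Neumann series then gives a unique solution $w\in W^{2,r}$ with the prescribed symmetries. Its norm is bounded independently of $Y$, and it depends continuously on $Y\in C^1$.

The embedding $W^{2,r}\subset C^1$ is compact, so the map $Y\mapsto X_0+w$ has a fixed point $X$ by Schauder's theorem. As $X\in C^{1,\gamma}$ for some $\gamma>0$, the corresponding coefficient $A$ is H\"older continuous. Schauder theory~\cite[Chapter 6]{GT} then shows that $X\in C^{2,\gamma}([0,S]\times\TT)$. It satisfies
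\[
X_{tt}+T_X\,\pd_y\tilde q(X_y)=0\,,\qquad\tilde q(\si):=\int_0^\si q'([s])\,ds\,.
\]

The difference $d:=X(t,y+h)-X(t,y)$ solves $d_{tt}+\pd_y(Bd_y)=0$ for some function $B$ with $A_0\leq B\leq1$, and $d_t(S)=0$. Testing this equation with $(\pm d-\|d(0)\|_{L^\infty})_+$ gives~\eqref{E.modulus}. In particular $|X_y|\leq\Lambda$, so the truncation has no effect and $X$ solves~\eqref{E.reduced}. If $X\in C^{k,\gamma}$, then $Tq'(X_y)\in C^{k-1,\gamma}$, and hence $X\in C^{k+1,\gamma}$. Thus $X$ is smooth.
\end{proof}

From now on we fix $0<\alpha<\frac14$ and set
\[
a:=\frac\alpha{1-2\alpha}\in\Big(0,\frac12\Big)\,.
\]
We apply Lemma~\ref{L.existence}, with $S\geq2$, to the Weierstrass sums
\begin{equation}\label{E.X0}
X_0(y):=\sum_{j=0}^n2^{-(1-\alpha)j}\cos(2\pi2^jy)\,,
\end{equation}
which are bounded in $C^{1-\alpha}(\TT)$ uniformly in $n$. The mean of $X(t)$ is an affine function of $t$, and the boundary conditions force it to vanish. Hence~\eqref{E.modulus} implies that
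\begin{equation}\label{E.Holder}
\|X(t)\|_{C^{1-\alpha}}\leq C\qquad\text{for all }t\in[0,S]\,,
\end{equation}
with $C$ depending only on $\alpha$. In the next statement, $\Delta_j$ is the usual Littlewood--Paley projection to frequencies of size $2^j$, $j\geq0$.

\begin{proposition}\label{P.estimates}
There are constants $s_0\in(0,1]$ and $C>c>0$, depending only on $\alpha$, with the following property. If $0<\delta<s_0/4$, and $n$ is large enough in terms of $\alpha$ and $\delta$, then the solution above satisfies:
\begin{enumerate}
\item $L$ is nonincreasing on $[0,S]$, $\ka(s_0)\leq1$, and $L(t)\leq Ct^{-a}$ for $0<t\leq s_0$.
\item $L(t)\geq ct^{-a}$ for $\delta\leq t\leq s_0$.
\item $\big\|U(\delta)-\tau^{-1}\big(X(2\tau)-X(\tau)\big)\big\|\leq C\tau^a$ for $\delta\leq\tau\leq s_0/4$.
\item $\|\Delta_jU(\delta)\|_{L^\infty}\leq C2^{-\alpha j}$ whenever $s_02^{-(1-2\alpha)j}\geq\delta$.
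\end{enumerate}
\end{proposition}

\begin{proof}
All constants in this proof depend only on $\alpha$.

\smallskip
(1) By~\eqref{E.convex}, $L$ is convex and $L'(S)=0$, so $L$ is nonincreasing. Let $X^\ell$ be a mollification of $X$ in $y$ at scale $\ell\leq1$. Since $q\si\geq m-1$, the bound~\eqref{E.Holder} gives
\[
L-1\leq\int_\TT q\,X^\ell_y\,dy-\int_\TT(X-X^\ell)\,\pd_yq\,dy\leq C_1\ell^{-\alpha}+C_1\ell^{1-\alpha}\|\pd_yq\|\,.
\]
If $L\geq L_*:=\max\{2,4C_1\}$, we can choose $\ell$ with $C_1\ell^{-\alpha}=L/4$, and we find that $\|\pd_yq\|\geq1/\ell=cL^{1/\alpha}$.

Since $\ka'\geq1$, there is a time $s\in(0,1]$ with $\ka(s)=1$. On $[0,s]$ we have $T\geq Z(1)L^{-3}$, so~\eqref{E.convex} yields
\[
L''\geq cL^{\frac2\alpha-3}\qquad\text{at the times in $[0,s]$ at which }L\geq L_*\,.
\]
We now argue as Keller~\cite{Keller} and Osserman~\cite{Osserman}. Suppose that $t\in(0,s]$ and $L(t)\geq L_*$. The last inequality then holds on all of $[0,t]$. Multiplying it by $-L'\geq0$ and integrating, we get
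\[
L'(\tau)^2\geq c\Big(L(\tau)^{\frac2\alpha-2}-L(t)^{\frac2\alpha-2}\Big)>0\qquad\text{for }0\leq\tau<t\,.
\]
Therefore
\[
t\leq C\int_{L(t)}^\infty\Big(\lambda^{\frac2\alpha-2}-L(t)^{\frac2\alpha-2}\Big)^{-1/2}d\lambda\leq CL(t)^{2-\frac1\alpha}\,,
\]
which means that $L(t)\leq Ct^{-a}$. The same bound is trivial if $L(t)<L_*$. Because $a<\frac12$, we conclude that $1=\ka(s)\leq Cs^{1-2a}$. Thus $s$ is bounded below by a positive constant $s_0$, and (1) follows. This part holds for every $n$.

\smallskip
(2) We will use the elementary inequality
\begin{equation}\label{E.Landau}
\sup_{[0,\tau]}|\varphi'|\leq\frac2\tau\sup_{[0,\tau]}|\varphi|+\tau\sup_{[0,\tau]}|\varphi''|\,.
\end{equation}
Fix $\tau\in[\delta,s_0]$, and let $k=2^j\geq1$ be the largest power of $2$ such that
\begin{equation}\label{E.k}
k^{2-\alpha}\leq L(\tau)^3\tau^{-2}\,.
\end{equation}
By (1), the right-hand side is at most $C\delta^{-3a-2}$. We take $n$ so large that this forces $j\leq n$.

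Consider the Fourier coefficient
\[
\varphi(t):=2\int_\TT X(t,y)\cos(2\pi ky)\,dy\,.
\]
By~\eqref{E.X0} and~\eqref{E.Holder}, $\varphi(0)=k^{\alpha-1}$ and $|\varphi|\leq Ck^{\alpha-1}$. Since $|q|\leq1$ and $L$ is nonincreasing, the equation for $X$ and~\eqref{E.k} show that
\[
|\varphi''|\leq CkL(\tau)^{-3}\leq Ck^{\alpha-1}\tau^{-2}\qquad\text{on }[0,\tau]\,.
\]
By~\eqref{E.Landau}, $|\varphi'|\leq Ck^{\alpha-1}/\tau$ on $[0,\tau]$. Hence $\varphi(\mu\tau)\geq\frac12k^{\alpha-1}$ for some constant $\mu\in(0,1)$. An integration by parts gives $L\geq\|X_y\|_{L^1}\geq\pi k|\varphi|$, so the maximality of $k$ implies that
\[
L(\mu\tau)\geq k^\alpha\geq c\,\big(L(\tau)^3\tau^{-2}\big)^{\frac\alpha{2-\alpha}}\,.
\]

Set $M(\tau):=\tau^aL(\tau)$. As $(3a+2)\frac\alpha{2-\alpha}=a$, we have proved that
\[
M(\mu\tau)\geq c_1M(\tau)^\vartheta\qquad\text{for }\delta\leq\tau\leq s_0\,,\qquad\text{where }\vartheta:=\frac{3\alpha}{2-\alpha}<1\,.
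\]
Since $M(s_0)\geq s_0^a$, induction gives $M(\mu^is_0)\geq\min\{s_0^a,\,c_1^{1/(1-\vartheta)}\}$ as long as $\mu^is_0\geq\delta$. The monotonicity of $L$ then yields (2).

\smallskip
(3) Let $\delta\leq t\leq s_0/2$. By convexity and (1), $|L'(t)|\leq2L(t/2)/t\leq Ct^{-1-a}$. By (2), $T\leq Ct^{3a}$ on $[t,2t]$. Using~\eqref{E.convex}, we obtain
\[
\int_t^{2t}\|U_t\|\leq\bigg(\int_t^{2t}T\bigg)^{1/2}\bigg(\int_t^{2t}L''\bigg)^{1/2}\leq Ct^{\frac{1+3a}2}|L'(t)|^{1/2}\leq Ct^a\,.
\]
Summing over dyadic intervals, $\|U(t)-U(\delta)\|\leq C\tau^a$ for all $t\in[\delta,2\tau]$. Averaging over $t\in[\tau,2\tau]$ proves (3).

\smallskip
(4) Let $k=2^j$ and $\tau:=s_0k^{2\alpha-1}\in[\delta,s_0]$. On $[0,\tau]$, the bound~\eqref{E.Holder}, the equation for $X$ and (2) give
\[
\|\Delta_jX\|_{L^\infty}\leq Ck^{\alpha-1}\,,\qquad\|\Delta_jX_{tt}\|_{L^\infty}\leq CkL(\tau)^{-3}\leq Ck\tau^{3a}\,.
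\]
Since $1+3a=\frac{1+\alpha}{1-2\alpha}$, it follows from~\eqref{E.Landau} that
\[
\|\Delta_jU(\delta)\|_{L^\infty}\leq Ck^{\alpha-1}\tau^{-1}+Ck\tau^{1+3a}\leq Ck^{-\alpha}\,.\qedhere
\]
\end{proof}

All the ingredients of the main theorem are now in place.

\begin{proof}[Proof of Theorem~\ref{T.main}]
Let $c_0:=|Z'(1)|\,s_0$, which depends only on $\alpha$, and fix $S\geq2$ such that $Z(S)\leq\eta c_0$. Take a sequence $\delta_i\to0$, and let $(X_i,\ka_i)$ be the solution considered in Proposition~\ref{P.estimates} for $\delta=\delta_i$. We will use it on the interval $[\delta_i,S]$.

We claim that the sequence $U_i(\delta_i)$ is precompact in $L^2(\TT)$. Indeed, fix a small $\tau>0$. By~\eqref{E.Holder} and Proposition~\ref{P.estimates}(3), all but finitely many of its terms lie within distance $C\tau^a$ of a bounded subset of $C^{1-\alpha}(\TT)$, and such a set is precompact in $L^2(\TT)$. Hence the sequence is totally bounded.

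After extracting a subsequence, $U_i(\delta_i)$ converges in $L^2(\TT)$ to a function $U_*$ with zero mean. Proposition~\ref{P.estimates}(4) gives $\|\Delta_jU_*\|_{L^\infty}\leq C2^{-\alpha j}$ for every $j$, so $U_*\in C^\alpha(\TT)$. By Proposition~\ref{P.estimates}(2), the initial energy of the jets tends to zero:
\begin{equation}\label{E.initial}
Z(\ka_i(\delta_i))\,L_i(\delta_i)^{-2}\leq C\delta_i^{2a}\,.
\end{equation}
Integrating~\eqref{E.energy} over $[\delta_i,s_0]$, where $\ka_i\leq1$, and letting $i\to\infty$, we deduce that $\|U_*\|^2\geq c_0$. At the final time we have $\ka_i(S)\geq S$, so
\begin{equation}\label{E.final}
U_i(S)=0\,,\qquad Z(\ka_i(S))\,L_i(S)^{-2}\leq Z(S)\leq\eta\|U_*\|^2\,.
\end{equation}
Furthermore, Proposition~\ref{P.estimates}(1) shows that
\begin{equation}\label{E.kappa}
0\leq\ka_i\leq1+SL_i(s_0)^2\leq K\qquad\text{on }[0,S]\,,
\end{equation}
with $K$ independent of $i$.

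Let $C_i$ be the constant of Proposition~\ref{P.gluing} for the solution $(X_i,\ka_i)$ on $[\delta_i,S]$, and suppose that the proposition applies to all viscosities below $\nu_i$. For small $\nu$, choose an index $i=i(\nu)$ which tends to infinity as $\nu\to0$, but so slowly that
\[
\nu<\nu_i\qquad\text{and}\qquad S^3C_i\leq\log\frac1\nu\,.
\]
Put $\lambda:=S-\delta_i\in[1,S]$, and let $(u,p,f)$ be the solution given by Proposition~\ref{P.gluing} for the viscosity $\nu/\lambda$. Then
\[
u^\nu(t):=\lambda u(\delta_i+\lambda t)\,,\qquad p^\nu(t):=\lambda^2p(\delta_i+\lambda t)\,,\qquad f^\nu(t):=\lambda^2f(\delta_i+\lambda t)
\]
is a smooth solution of~\eqref{E.NS}. We set $U_0:=SU_*$.

Assertion (1) follows from~\eqref{E.norms} and~\eqref{E.initial}, assertion (2) from~\eqref{E.force}, and assertion (3) from~\eqref{E.norms} and~\eqref{E.kappa}. By~\eqref{E.norms} and~\eqref{E.final},
\[
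\limsup_{\nu\to0}\|u^\nu(1)\|^2\leq\eta\|u_0\|^2\,.
\]
Since $\|u^\nu(t)\|\leq\|u^\nu(0)\|+\int_0^1\|f^\nu\|\,ds$ is bounded, the work done by the force tends to zero. Integrating~\eqref{E.balance} over $[0,1]$, we obtain (4).
\end{proof}

\begin{remark}
The theorem is consistent with the results of~\cite{JLLN,LMP}, because compactness is lost immediately after the initial time. By Proposition~\ref{P.estimates}, at a small time $t>0$ the jets hold an energy comparable to $t^{2a}$, at length scales which tend to zero with $\nu$. This energy has been taken from the shear flow. As $2a<1$, it is much larger than the amount dissipated up to that time, which is comparable to $t$.
\end{remark}

\section{Rigidity results}

It remains to prove Proposition~\ref{P.enstrophy} and Theorem~\ref{T.rigid}.

\begin{proof}[Proof of Proposition~\ref{P.enstrophy}]
The vorticity $\omega:=\nabla^\perp\cdot u^\nu$ satisfies $\|\omega\|=\|\nabla u^\nu\|$ and
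\[
\pd_t\omega+u^\nu\cdot\nabla\omega=\nu\Delta\omega+\nabla^\perp\cdot f^\nu\,.
\]
Hence
\[
\frac d{dt}\,\frac12\|\omega\|^2=-\nu\|\nabla\omega\|^2-\int_{\TT^2}f^\nu\cdot\nabla^\perp\omega\leq\frac1{4\nu}\|f^\nu\|^2\,,
\]
and the estimate follows by integration. If $u^\nu(0)$ is a mollification of $u_0\in C^\alpha$ at scale $\sqrt\nu$, then $\nu\|\nabla u^\nu(0)\|^2\leq C\nu^\alpha$, which gives the last assertion.
\end{proof}

The remaining proof is a relative energy argument with a mollified reference flow.

\begin{proof}[Proof of Theorem~\ref{T.rigid}]
Assume that the conclusion fails. Then there are $t_*\in(0,1]$ and $K>0$ such that, along a subsequence, $\ka_i\leq K$ on $[0,t_*]$. In what follows, constants depend on $K$ and $U_0$.

Let $U_0^\ell$ be a mollification of $U_0$ at scale $\ell\leq1$, so that
\[
\|U_0-U_0^\ell\|\leq C\ell^{1/4}\,,\qquad\|\pd_yU_0^\ell\|_{L^\infty}\leq C\ell^{-3/4}\,,
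\]
and define
\[
\mathcal E_i(t):=\|U_i(t)-U_0^\ell\|^2+\frac{Z(\ka_i(t))}{L_i(t)^2}\,.
\]
The hypotheses imply that $\limsup_i\mathcal E_i(0)\leq C\ell^{1/2}$. On $[0,t_*]$ we have $L_i\geq c\,\mathcal E_i^{-1/2}$, and hence $T_i\leq C\mathcal E_i^{3/2}$. By~\eqref{E.energy} and the equation for $U_i$,
\[
\mathcal E_i'=Z'(\ka_i)-2T_i\int_\TT q(\pd_yX_i)\,\pd_yU_0^\ell\,dy\leq C\ell^{-3/4}\mathcal E_i^{3/2}\,.
\]
Integrating this inequality, we find that
\[
\liminf_{i\to\infty}\mathcal E_i(t)^{-1/2}\geq c_2\ell^{-1/4}-C_2\,t\,\ell^{-3/4}\qquad\text{for }0<t\leq t_*\,.
\]
For each small enough $t$ we may choose $\ell^{1/2}=2C_2t/c_2$, which gives $\liminf_iL_i(t)^2\geq c/t$. By Fatou's lemma,
\[
\liminf_{i\to\infty}\ka_i(t_*)\geq\int_0^{t_*}\liminf_{i\to\infty}L_i(t)^2\,dt=\infty\,.
\]
This contradicts the bound $\ka_i(t_*)\leq K$.
\end{proof}

\end{document}
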